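\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\ee}{\mathrm{e}}

\begin{document}

\title{Note on the Number of Triangular Embeddings of Complete Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the number of triangular embeddings of $K_n$, up to a factor
$\ee^{o(n^2)}$, for all $n$ allowed by Euler's formula. It is
$((1+o(1))\,n/\ee^2)^{n^2/3}$ in the orientable case and
$((1+o(1))\sqrt2\,n/\ee^2)^{n^2/3}$ in the nonorientable case.
The same construction counts the minimal triangulations of every surface of
large genus, and it gives the number of irreducible triangulations up to a
factor exponential in the genus.
\end{abstract}

\section{Introduction}
\label{intro}

We call an embedding of a simple graph with at least four vertices in a closed
surface a {\em triangulation\/} if every face is a disc bounded by a 3-cycle.
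Triangulations which differ by a homeomorphism are {\em equivalent}.
The {\em Euler genus\/} of a surface is $g=2-\chi$, and a triangulation with
$n$ vertices has $3(n+g-2)$ edges. A triangulation is {\em minimal\/} if its
surface has no triangulation with fewer vertices. It is {\em irreducible\/} if
no edge can be contracted to give another triangulation of the surface.
Every triangulation whose graph is complete is minimal, and every minimal
triangulation is irreducible.

The Klein bottle has 29 irreducible triangulations~\cite{LN,S1}, and the
nonorientable surface of genus 4 already has 6297982~\cite{S2}. For larger
surfaces one asks how fast such numbers grow, and the most studied form of the
question concerns complete graphs. By the Map Color Theorem~\cite{R}, for
$n>7$ the graph $K_n$ triangulates an orientable surface exactly when
$n\equiv0,3,4,7\pmod{12}$, and a nonorientable surface exactly when
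$n\equiv0,1\pmod3$. Lawrencenko, Negami, and White~\cite{LNW} found three
nonequivalent orientable triangulations with graph $K_{19}$. Current graphs
give families of size exponential in $n$~\cite{KV}. Bonnington, Grannell,
Griggs, and \v{S}ir\'a\v{n}~\cite{BGGS} obtained $2^{n^2/54-O(n)}$
triangulations for $n\equiv7,19\pmod{36}$. The best lower bounds known to us
are those of Grannell and Griggs~\cite{GG} and of Grannell and
Knor~\cite{GK1,GK2}. They have the form $n^{an^2}$, where $a$ is a small
constant and $n$ runs through special infinite families. The elementary upper
bound is $n^{n^2/3}$, and the true rate of growth has remained open.
Theorem~\ref{thm1} determines it and Theorem~\ref{thm2} treats arbitrary
surfaces. The lower bounds in both come from Lemma~\ref{main}.

Throughout we put $\kappa=1$, $r=6$ in the orientable case and $\kappa=2$,
$r=3$ in the nonorientable case. Euler's formula then requires the number of
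edges to be congruent to $3n$ modulo $r$. Logarithms are natural.

\begin{thm}
\label{thm1}
Let $n\to\infty$ with $n\equiv0,3,4,7\pmod{12}$ in the orientable case and
$n\equiv0,1\pmod3$ in the nonorientable case. The number of nonequivalent
triangulations with graph $K_n$ is
\begin{equation}
\label{count}
\Bigl((1+o(1))\,\frac{\sqrt{\kappa}\,n}{\ee^2}\Bigr)^{n^2/3}.
\end{equation}
\end{thm}

\begin{thm}
\label{thm2}
A surface of Euler genus $g$ has $((1+o(1))\,6\kappa g/\ee^4)^g$ nonequivalent
minimal triangulations. The number of its nonequivalent irreducible
triangulations lies between this number and $(Cg)^g$, where $C$ is an absolute
constant.
\end{thm}

\begin{lem}
\label{main}
Let $G$ have $n$ vertices, minimum degree at least $n-3$, and $m$ edges, where
$m\equiv3n\pmod r$. Then the number of nonequivalent triangulations of the
given orientability with graph $G$ is at least~\textnormal{(\ref{count})},
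where the $o(1)$ depends only on $n$.
\end{lem}

In~\cite{LN,S1} irreducible triangulations are produced by fixing a partial
structure which has quadrilateral regions and deciding last which diagonal
each region receives. Our construction has a similar feature. Our partial structure is small,
and the faces around it are chosen at random. Its diagonals can then be set so
as to supply exactly those edges which the random choice has left out.

The plan of reserving random edges, preparing a structure which absorbs any
part of them, and covering the rest at random comes from design theory. We
follow its arrangement by Delcourt and Postle~\cite{DP}.
Formula~(\ref{count}) is the analogue of Keevash's count of Steiner triple
systems~\cite{K}. The random process is R\"odl's nibble~\cite{Ro}, which was
used for nearly triangular embeddings in~\cite{AG,RT}. What has to be added
here is that all faces are triangles and that the faces at every vertex form a
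single cycle.

In Section~\ref{upper} we prove the upper bounds and deduce the theorems from
Lemma~\ref{main}. The rest of the note proves the lemma. In
Section~\ref{partial} we build the partial structure. In
Sections~\ref{weights} and~\ref{select} we choose almost all of the faces and
count the choices. In Section~\ref{complete} we complete each choice to a
triangulation.

\section{Upper Bounds}
\label{upper}

A triangulation on $n$ given vertices is determined by its list of faces, and
an equivalence class contains at most $n!=\ee^{o(n^2)}$ lists. So it is enough
to count lists. We use the entropy argument of Linial and Luria~\cite{LL}.

Fix a graph with $n$ vertices and $m=n^2/2-O(n)$ edges, and replace each edge
by two {\em points}. In the orientable case the points are the two directions
of the edge, and a {\em triple\/} is a directed 3-cycle. In the nonorientable
case a triple consists of one point from each edge of a 3-cycle. A point lies
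in at most $D=\kappa^2n$ triples. Each list of faces gives at least $\kappa^m$
partitions of the points into triples, and each of these determines the list.

Let $X$ be a uniformly random partition into triples. Give the points
independent uniform values in $[0,1]$ and visit them in decreasing order. When
a point $a$ is visited, reveal its triple if this is not yet known. If $a$ has
value $s$, its triple is still unknown with probability $s^2$. Assume that it
is. At most eight triples at $a$ lie on the same 3-cycle as a triple of $X$.
Any other triple at $a$ meets three different triples of $X$, so it avoids all
revealed triples with conditional probability $s^6$. By the chain rule and
Jensen's inequality the entropy of $X$ is at most
\[
2m\int_0^1s^2\log(8+Ds^6)\,ds=\frac{2m}{3}\,(\log D-2+o(1)).
\]
After division by $\kappa^m$ we find that~(\ref{count}) is an upper bound for
the number of lists. With Lemma~\ref{main} this proves Theorem~\ref{thm1}.

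For Theorem~\ref{thm2} let $g$ be large and let $n\ge4$ be least such that
$j=\binom n2-3(n+g-2)\ge0$. Then $j<n-1$ and $n^2=6g+O(\sqrt g)$. No
triangulation of the surface has fewer than $n$ vertices. Lemma~\ref{main}
applies to $K_n$ with the edges of a path of length $j$ removed, so the
minimal triangulations have exactly $n$ vertices. There are at most $n^{2n}$
graphs with $n$ given vertices and $j$ nonedges. Hence the number of minimal
triangulations is~(\ref{count}), which equals
$((1+o(1))\,6\kappa g/\ee^4)^g$.

An irreducible triangulation has at most $13g-4$ vertices by a theorem of
Joret and Wood~\cite{JW}. Delete the edges crossed by a spanning tree of the
dual. There remains an embedding with one face, consisting of a spanning tree
and $g$ other edges. Cutting these $g$ edges in the middle gives a plane tree
with $O(g)$ edges and $2g$ marked leaves, for which there are $2^{O(g)}$
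possibilities. To recover the triangulation we pair the marked leaves in one
of at most $(2g)^g$ ways, decide which of the $g$ edges are twisted, and
triangulate the face in one of $2^{O(g)}$ ways. This proves
Theorem~\ref{thm2}.

\section{Construction of the Partial Structure}
\label{partial}

From now on $G$ is as in Lemma~\ref{main}, $n$ is large, and implied constants
are absolute. Put
\[
p=(\log n)^{-2},\qquad \ell=\lceil p^{-50}\rceil,\qquad \beta=1/\ell .
\]
We use two inequalities from~\cite{M}. Let $Y$ be a function of independent
variables, the $i$th of which can change $Y$ by at most $c_i\le c$. Then
\begin{equation}
\label{bd}
\Pr(|Y-\mathbb EY|\ge s)\le2\exp\Bigl(-2s^2\Big/\sum c_i^2\Bigr).
\end{equation}
If the $i$th variable is $1$ with probability $\pi_i$ and is $0$ otherwise,
then also
\begin{equation}
\label{bern}
\Pr(|Y-\mathbb EY|\ge s)\le2\exp\Bigl(-s^2\Big/\bigl(2\sum\pi_ic_i^2+cs\bigr)\Bigr).
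\end{equation}
In each application the bound is below $\exp(-n^{1/4})$. There are only
polynomially many applications, so we may assume that all the estimates hold
together.

A {\em patch\/} is an oriented polygon in $G$ with three, four, or five
distinct vertices, divided into triangular faces by diagonals which are edges
of $G$. The partial structure consists of edge-disjoint patches and a list of
further edges. An edge is {\em taken\/} once it has been given one of these
roles. Each vertex will be on $O(pn)$ taken edges.

{\em Step 1. Triangles.}
Let $\mathcal Z$ be a maximal family of edge-disjoint 3-cycles such that each
vertex is on at most $pn$ of them. Then $|\mathcal Z|\ge pn^2/10$. Otherwise
fewer than $n/3$ vertices would have reached the limit, and the others would
span a 3-cycle of edges not yet used. Each member of $\mathcal Z$ becomes a
patch.

{\em Step 2. Reserve edges.}
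Put each untaken edge into a graph $H$ independently with probability $p$.
Say that $Z\in\mathcal Z$ is {\em joined\/} to a set $S$ if every vertex of
$Z$ is adjacent in $H$ to every vertex of $S$. Let $|S|\le7$. Only $O(pn)$
vertices lie in $S$ or fail to have an untaken edge to some vertex of $S$, and
they are on $O(p^2n^2)$ members of $\mathcal Z$. So the expected number of
members joined to $S$ is at least $p^{22}n^2/11$. This number depends on at
most $7n$ edges, each of which changes it by at most $n$. By~(\ref{bd}) we can
fix $H$ with maximum degree at most $2pn$ so that
\begin{equation}
\label{joined}
\text{at least $p^{22}n^2/20$ members of $\mathcal Z$ are joined to each $S$
with $|S|\le7$.}
\end{equation}

{\em Step 3. The list.}
List the edges of $H$, and after each of them insert $r$ untaken edges, called
{\em spare\/} edges. Any $r+1$ consecutive terms include just one edge of $H$.
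We choose the spare edges so that any $r+1$ consecutive terms are
vertex-disjoint.

{\em Step 4. Switches.}
For each set of $r$ edges lying within $r+1$ consecutive terms of the list we
build a {\em switch}, and we call these edges its {\em targets}. A switch has
a {\em core}, whose vertices are not on the targets, and $r$ {\em extra\/}
edges between vertices of the core.

In the orientable case the core consists of two triangular patches
$a_1a_5a_3$ and $a_2a_4a_6$, oriented in this way. The extra edges are the six
edges $a_ia_{i+1}$, with indices modulo 6. Replacing the two faces by the
annulus with faces $a_ia_{i+1}a_{i+2}$ adds a handle and adds exactly the
extra edges (Fig.~\ref{switch}c). The chosen orientations make this operation
preserve orientability.

In the nonorientable case the core is a pentagonal patch $b_1b_2b_3b_4b_5$
with diagonals $b_1b_3$ and $b_1b_4$. The extra edges are the other three
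diagonals. Replacing the pentagon by the M\"obius band with faces
$b_ib_{i+1}b_{i+3}$, with indices modulo 5, adds a crosscap and again adds
exactly the extra edges.

Match the extra edges with the targets. If the extra edge $xy$ is matched with
the target $uv$, add the quadrilateral patch $xuyv$ with diagonal $xy$
(Fig.~\ref{switch}a). The patches of a switch are edge-disjoint because its
targets are vertex-disjoint. To {\em turn on\/} the switch, give each of its
quadrilaterals the other diagonal (Fig.~\ref{switch}b) and then replace the
core. The net effect on the graph is to add the $r$ targets and nothing else.

\begin{figure}
\begin{center}
\setlength{\unitlength}{2.6pt}
\small
\begin{picture}(126,32)(-4,-3)
\thicklines
\multiput(0,15)(34,0){2}{\line(1,1){10}}
\multiput(0,15)(34,0){2}{\line(1,-1){10}}
\multiput(10,25)(34,0){2}{\line(1,-1){10}}
\multiput(10,5)(34,0){2}{\line(1,1){10}}
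\put(0,15){\line(1,0){20}}
\put(44,5){\line(0,1){20}}
\multiput(-2,15)(34,0){2}{\makebox(0,0){$x$}}
\multiput(22,15)(34,0){2}{\makebox(0,0){$y$}}
\multiput(10,27)(34,0){2}{\makebox(0,0){$u$}}
\multiput(10,3)(34,0){2}{\makebox(0,0){$v$}}
\put(68,8){\line(1,0){42}}
\put(75,22){\line(1,0){42}}
\multiput(68,8)(14,0){4}{\line(1,2){7}}
\multiput(75,22)(14,0){3}{\line(1,-2){7}}
\put(68,5){\makebox(0,0){$a_1$}}
\put(82,5){\makebox(0,0){$a_3$}}
\put(96,5){\makebox(0,0){$a_5$}}
\put(110,5){\makebox(0,0){$a_1$}}
\put(75,25){\makebox(0,0){$a_2$}}
\put(89,25){\makebox(0,0){$a_4$}}
\put(103,25){\makebox(0,0){$a_6$}}
\put(117,25){\makebox(0,0){$a_2$}}
\put(10,-2){\makebox(0,0){(a)}}
\put(44,-2){\makebox(0,0){(b)}}
\put(92,-2){\makebox(0,0){(c)}}
\end{picture}
\caption{The two states of a quadrilateral, and the handle of a switch.}
\label{switch}
\end{center}
\end{figure}

It remains to check that Steps 3 and 4 can be carried out with untaken edges.
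We choose the ends of the spare edges and the vertices of the cores one at a
time. We never choose a vertex which has already been chosen $1000pn$ times or
more. If $H$ has $N\le pn^2$ edges, then there are at most $6N$ spare edges
and $49N$ switches. So at most $306N$ choices are made, and our rule forbids
fewer than $n/3$ vertices. Each listed edge is a target of at most 49
switches, so each vertex stays on $O(pn)$ taken edges and $O(pn)$ patches. A
new vertex must differ from $O(1)$ vertices and have untaken edges to $O(1)$
vertices. This forbids only $O(pn)$ more, so a choice always exists.

\section{Weights and Labels}
\label{weights}

Let $G'$ be $G$ without the listed edges. An edge of $G'$ which is in no patch
is {\em plain}. Each vertex is on $n-O(pn)$ plain edges.

As usual~\cite{MT}, an embedding of $G'$ is given by a cyclic order of the
edges at each vertex and a set of twisted edges. A {\em side\/} of an edge is
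a choice of a sign at each of its ends. The sign is $+$ if the side faces the
next edge in the cyclic order at that end, and $-$ if it faces the previous
one. An untwisted edge {\em has\/} the two sides with unequal signs, and a
twisted edge has the two sides with equal signs.

A {\em tile\/} is a 3-cycle in which, at each vertex, one of the two edges is
marked $+$ and the other is marked $-$. It thus specifies one side of each of
its edges, and it {\em fits\/} if the edges have these sides. A tile which
fits is a face if, at each of its vertices, the edge marked $-$ follows the
edge marked $+$. Two distinct sides lie on at most one common tile.

The edges of the patches are untwisted, and their faces are tiles according to
their orientations. In the orientable case no edge is twisted, and we consider
only tiles which fit. In the nonorientable case we twist each plain edge
independently with probability $1/2$. In both cases a side lies on $\kappa$
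tiles of each 3-cycle through its edge.

A side is {\em free\/} if its edge has it and it is not on a face of a patch.
Let $2d(v)$ be the number of free sides of the edges at $v$, and let
$3F=\sum d(v)$ be the number of all free sides. These numbers do not depend on
the twists, and
\[
d(v)=n-O(pn),\qquad F=n^2/3-O(pn^2).
\]

{\em Weights.}
For a patch $P$ let $C(P)$ be the set of vertices which have plain edges to
all vertices of $P$. Then $|C(P)|=n-O(pn)$. For a plain edge $f$ let $c(f)$ be
the sum of $1/|C(P)|$ over the patches $P$ such that $f$ has one end in $P$
and the other in $C(P)$. Then $c(f)=O(p)$.

We claim that the 3-cycles $T$ of plain edges can be given weights
$u(T)=(1+O(p))/n$ which sum to $1-c(f)$ on each plain edge $f$. The following
correction is from~\cite{BKLMO}. Start with the weights $1/n$, which leave a
deficit $\delta(f)=O(p)$ on $f$. For a copy $Q$ of $K_5$ containing $f$, give
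a 3-cycle of $Q$ the value $-1/6$ if it contains exactly one end of $f$, and
the value $1/3$ otherwise. These values sum to $1$ on $f$ and to $0$ on every
other edge. For each $f$, average them over all copies $Q$ of plain edges
containing $f$, multiply by $\delta(f)$, and add the result to the weights.
Each $f$ is in at least $n^3/7$ copies and each $T$ is in at most $n^2/2$. So
each weight changes by $O(p/n)$, which proves the claim.

Give each tile on a 3-cycle $T$ of plain edges the weight $\kappa u(T)$. If
$xy$ is a boundary edge of a patch $P$ and $z\in C(P)$, give each tile on
$xyz$ which uses the free side of $xy$ the weight $\kappa/|C(P)|$. All other
tiles are discarded. Every weight $w(T)$ is $(1+O(p))\kappa/n$, and every
remaining tile has at most one edge in a patch. Moreover,
\begin{equation}
\label{one}
\mathbb E\Bigl[\,\sum_{T\ni a,\ T\text{ fits}}w(T)\ \Big|\ a\text{ is free}\Bigr]=1
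\end{equation}
for each side $a$ which can be free.

Indeed, if $a$ is on the boundary of $P$, then it lies on $\kappa|C(P)|$
tiles, each of which fits with probability $\kappa^{-2}$. Suppose that $a$ is
a side of a plain edge $f=xz$. The tiles with three plain edges contribute
$1-c(f)$ in the same way. If $x$ is in $P$ and $z\in C(P)$, then the free
sides of the two boundary edges of $P$ at $x$ have opposite signs at $x$.
Hence exactly one of the tiles associated with $P$ contains $a$, and it fits
with probability $\kappa^{-1}$. These tiles contribute $c(f)$.

{\em Labels.}
We now prevent the faces at a vertex from closing up too early. Divide the
edges of $G'$ at each vertex $v$ into {\em segments}. The edges at $v$ of one
patch, in their order, form a segment, and each plain edge forms a segment by
itself. A segment has at most four edges. Label the edges of each segment by
consecutive increasing integers, starting from a uniformly random element of
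$\{1,\dots,\ell\}$. All these starting labels are independent, and an edge has
one label at each end.

A tile is {\em admissible\/} if it fits and, at each of its vertices, the
label of the edge marked $-$ is one more than the label of the edge marked
$+$. The two edges lie in different segments. So the condition at one vertex
has probability between $(1-4\beta)/\ell$ and $1/\ell$, and it has probability
at most $1/\ell$ when one of the two labels is given. The conditions at the
three vertices are independent.

Put $W(T)=\ell^3w(T)$, so that $W(T)\le n^{-1+o(1)}$. With probability
$1-o(1)$ the following hold.
\begin{itemize}
\item[(a)] The admissible tiles on each free side have total $W$-weight at
most $1+\beta$.
\item[(b)] The admissible tiles at each vertex $v$ have total $W$-weight
between $(1-13\beta)d(v)$ and $(1+\beta)d(v)$.
\end{itemize}
For~(a), condition on the twist and the two labels of the edge in question.
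By~(\ref{one}) the mean is at most $1$. The sum depends on $O(n)$ further
variables, each of which changes it by at most $n^{-1+o(1)}$, and we
use~(\ref{bd}) with $s=n^{-1/3}$. In~(b) the mean lies between
$(1-12\beta)d(v)$ and $d(v)$, because a tile at $v$ has two sides at $v$. The
$O(n)$ variables which involve an edge at $v$ change the sum by at most
$n^{o(1)}$, and the other $O(n^2)$ change it by at most $n^{-1+o(1)}$. We
use~(\ref{bd}) with $s=n^{2/3}$.

\section{Selection of the Tiles}
\label{select}

Assume (a) and (b). We select tiles in rounds $t=0,\dots,R-1$, where
$R=\lceil\ell\log\ell\rceil$. Put $x_t=(1-\beta)^t$, so that
$\beta/2\le x_R\le\beta$, and put $\zeta=n^{-1/10}$, so that $R\zeta\le\beta$.
At first every free side is {\em live}. A tile is live if it is admissible and
its three sides are live. We maintain the following at the start of round $t$.
\begin{itemize}
\item[(A)] The live tiles on each live side have total $W$-weight at most
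$(1+\beta+t\zeta)x_t^2$.
\item[(B)] The live tiles at each vertex $v$ have total $W$-weight
$(1\pm(13\beta+t\zeta))\,x_t^3d(v)$.
\end{itemize}

In round $t$ select each live tile $T$ independently with probability
\[
\pi(T)=\frac{\beta\,W(T)}{(1+2\beta)\,x_t^2}\le n^{-1+o(1)} .
\]
The sides of the selected tiles die. By~(A) the values $\pi(T)$ on a live side
sum to at most $\beta$. Each live side is also killed by an independent coin,
chosen so that its total probability of dying is exactly $\beta$. A selected
tile is {\em kept\/} if it shares no side with another selected tile. Let
$M_t$ be the set of tiles kept in round $t$.

We check (A) and (B) for the next round. Two sides of a live tile $T$ share no
other tile. So $k$ given sides of $T$ all survive with probability
$(1-\beta)^k(1+O(\pi(T)))$, for $k=2,3$.

For~(A), fix a live side $a$ and consider the weight of the live tiles on $a$
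whose other two sides survive. There are $O(n)$ such other sides. The
selections and coins which can kill them have total probability $O(n)$, and
each changes the weight by at most $n^{-1+o(1)}$. By~(\ref{bern}) the weight
is within $n^{-1/3}$ of its mean, and (A) follows.

For~(B), the selections and coins which can kill a side at $v$ have total
probability $O(n)$, and by~(A) each changes the weight at $v$ by $O(1)$. The
others have total probability $O(n^2)$, and each changes it by at most
$n^{-1+o(1)}$. The weight is within $n^{2/3}$ of its mean, and (B) follows.

Next we count the kept tiles at $v$. By~(B) the values $\pi(T)$ at $v$ sum to
$(1+O(\beta))\beta x_td(v)$. First reveal the selections at $v$, and count the
selected tiles at $v$ which share no side with another one at $v$. Then reveal
the other selections, which spoil each of these at most $n$ tiles with
probability at most $\beta$. In each stage the relevant selections have total
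probability $O(n)$, and each changes the count by at most 3.
By~(\ref{bern}),
\begin{itemize}
\item[(C)] each vertex $v$ is on $(1+O(\beta))\,\beta x_td(v)$ tiles of $M_t$.
\end{itemize}
Let $\mu_t$ be the sum of $\pi(T)$ over all live tiles. By (B), (C),
and~(\ref{bern}) with $s=n^{3/2}$,
\begin{itemize}
\item[(D)] $\mu_t$, $|M_t|$, and the number of selected tiles are all
$(1+O(\beta))\,\beta x_tF$.
\end{itemize}

Call the process {\em successful\/} if (a) and (b) hold and (A)--(D) hold in
every round. This has probability $1-o(1)$. The {\em output\/} is
$M=M_0\cup\dots\cup M_{R-1}$. Its tiles use only free sides and share no side.
Since $\sum_{t<R}\beta x_t=1-x_R$, every vertex $v$ is on $d(v)-O(\beta n)$ of
them. In particular $|M|=n^2/3-O(pn^2)$.

We now show that no output $M$ is likely. Fix a division of $M$ into sets
$M_t$ whose sizes satisfy~(D), and condition on a successful history before
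round $t$. A given set $U$ of at most $2\mu_t$ tiles is the selected set with
probability at most
\[
\ee^{-\mu_t}\prod_{T\in U}\frac{\pi(T)}{1-\pi(T)}
=\ee^{-(1+o(1))\mu_t}\prod_{T\in U}\pi(T).
\]
By~(D), $U$ consists of $M_t$ and at most $k$ other tiles, where
$k=O(\beta\mu_t)$. Summing over the other tiles contributes a factor of at
most $\sum_{i\le k}\mu_t^i/i!=\ee^{o(\mu_t)}$. So round $t$ succeeds and keeps
$M_t$ with probability at most
\[
\bigl(\theta\cdot\beta x_t\cdot x_t^{-3}\bigr)^{|M_t|},
\qquad\text{where }\theta=(1+o(1))\,\frac{\kappa\ell^3}{\ee\,n}.
\]
Multiply these bounds over the rounds. By~(D),
\[
\sum_t|M_t|\log\frac1{x_t}
\le(1+o(1))\,F\log\frac1{1-\beta}\,\sum_{t\ge0}\beta t(1-\beta)^t=(1+o(1))F,
\]
so the factors $x_t^{-3}$ contribute at most $\ee^{(3+o(1))|M|}$. The sum of
$\prod_t(\beta x_t)^{|M_t|}$ over all divisions of $M$ is
$(\sum_t\beta x_t)^{|M|}\le1$. Thus, given the labels and twists, the
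probability of success with output $M$ is at most
$((1+o(1))\,\kappa\ell^3\ee^2/n)^{|M|}$.

This probability is zero unless every tile of $M$ is admissible. The $3|M|$
corners of these tiles impose equations between the starting labels of pairs
of segments. The pairs form paths, since a segment has at most one successor
and one predecessor and the labels increase. So the equations hold with
probability at most $\ell^{-3|M|}$. The tiles also prescribe the twists of at
least $3|M|/2-O(pn^2)$ plain edges. Since $p\log n\to0$, the probability of
success with output $M$ is at most
$((1+o(1))\,\ee^2/(\sqrt\kappa\,n))^{n^2/3}$. Therefore the number of
successful outputs is at least~(\ref{count}).

\section{Completion of the Partial Structure}
\label{complete}

Fix a successful output $M$, with labels and twists which produce it. At each
vertex, the corners of the patches and of the tiles of $M$ give every edge at
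most one successor and at most one predecessor. The labels increase, so these
relations form disjoint paths. Join the paths in any way into one cyclic
order. We obtain a cellular embedding of $G'$, orientable if $\kappa=1$, in
which the tiles of $M$ and the faces of the patches are faces.

Call a face {\em open\/} if it is not a triangle. Each vertex has
$O(\beta n)$ corners in open faces. We remove these faces using $\mathcal Z$
and $H$. The graph stays simple and has minimum degree at least 2 throughout,
so any three consecutive vertices of a facial walk are distinct.

Let $w_1w_2\ldots w_k$ be an open face, and let $S$ be the set of vertices
$w_i$ with $i\le\min(k,7)$. Choose an unused $Z\in\mathcal Z$ which is joined
to $S$ by unused edges of $H$. Connect the open face to the face $Z$ by a
tube, preserving orientability if $\kappa=1$. The two faces become an annulus.
Name the vertices of $Z$ as $z_1,z_2,z_3$ in the direction in which
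$w_1,w_2,\dots$ run around it, and draw the edges of Table~\ref{table1} across
it. These are distinct edges of $H$, since each $z_i$ is connected to at most
three consecutive vertices.

\begin{table}
\caption{Edges drawn across the annulus}
\label{table1}
\begin{center}
\begin{tabular}{c|l|l|l|l}
\hline
$k$ & From $z_1$ & From $z_2$ & From $z_3$ & Open face remaining\\ \hline
$4$ & $w_1,w_2,w_3$ & $w_3,w_4$ & $w_4,w_1$ & none\\
$5$ & $w_1,w_2,w_3$ & $w_3,w_4,w_5$ & $w_5,w_1$ & none\\
$6$ & $w_1,w_2,w_3$ & $w_3,w_4,w_5$ & $w_5,w_6,w_1$ & none\\
$\ge7$ & $w_1,w_2,w_3$ & $w_3,w_4,w_5$ & $w_5,w_6,w_7$ &
$w_1z_1z_3w_7\ldots w_k$\\
\hline
\end{tabular}
\end{center}
\end{table}

If $k\le6$, all the new faces are triangles. If $k\ge7$, one open face of
length $k-3$ remains, and we treat it next. If its length is at least 7, we
number its corners so that those at $w_1,z_1,z_3,w_7$ are the second through
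the fifth. In either case these four corners disappear in the next step. So
every original corner receives at most three new edges. A vertex receives at
most five more each time it lies on the chosen $Z$.

We must show that $Z$ can always be found. There are
$O(\beta n^2)=O(p^{50}n^2)$ steps. Call a vertex {\em full\/} once it lies on
at least $p^{25}n$ used members of $\mathcal Z$, and never choose a $Z$ which
has a full vertex. Then $O(p^{25}n)$ vertices are full, and each vertex is on
$O(p^{25}n)$ used edges of $H$. A vertex is on at most $n$ members of
$\mathcal Z$. So only $O(p^{25}n^2)$ members are already used, have a full
vertex, or have a used edge to $S$. By~(\ref{joined}) a suitable $Z$ remains.

We reach a triangulation whose graph is $G'$ together with some edges of $H$.
The tiles of $M$ and the switches are untouched. Its number of edges is
congruent to $3n$ modulo $r$, and so is $m$. Hence the number of listed edges
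which are still missing is divisible by $r$. Divide them, in the order of the
list, into consecutive groups of $r$. All spare edges are missing, so each
group lies within $r+1$ consecutive terms and is the set of targets of a
switch. Turn on these switches. The result is a triangulation with graph $G$.
It is orientable if $\kappa=1$. If $\kappa=2$, then at least one crosscap has
been added and it is nonorientable.

Finally, a given list of faces arises from only $\ee^{o(n^2)}$ outputs $M$.
Indeed, $M$ lies on all but $O(pn^2)$ of the faces, and these exceptional
faces can be chosen in $\ee^{o(n^2)}$ ways. Around the vertices, the corners
of $M$ then form $O(pn^2)$ runs of consecutive corners. Two tiles on a common
edge give it opposite signs at each end, so each run can be marked in only two
ways. Dividing by $n!$ to account for equivalence leaves the
bound~(\ref{count}) unchanged. This proves Lemma~\ref{main}.

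\section{Remarks}
\label{remarks}

We close with three observations about the scope of the argument.

Firstly, {\em for all $n$, formula~\textnormal{(\ref{count})} counts the
nonequivalent cellular embeddings of $K_n$ of minimum orientable genus, or of
minimum nonorientable genus.} The congruence was used only in forming the
groups of missing edges. If the last group is incomplete, turn on the switch
whose targets are the last $r$ terms of the list. This creates fewer than $r$
parallel edges, each a diagonal of its own quadrilateral, and we delete them.
The embedding obtained has the least genus allowed by Euler's formula. For the
upper bound, the nontriangular faces of such an embedding have at most 20
sides altogether. They can be chosen in $n^{O(1)}$ ways, and the argument of
Section~\ref{upper} applies to the remaining points.

Secondly, the proofs use neither the Map Color Theorem nor the results of
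Ringel and of Jungerman and Ringel on minimal triangulations~\cite{R,JR}. They
treat all residues of $n$ alike, but they apply only when $n$ is very large.
Some restriction on $n$ is needed, since $K_7$ does not embed in the Klein
bottle.

Thirdly, Theorem~\ref{thm2} shows that the minimal triangulations account for
all the irreducible ones up to a factor $2^{O(g)}$. We have not determined the
best constant $C$ in that theorem.

\end{document}
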